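\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rk}[Thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fK}{\mathfrak K}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\psd}{p_{\mathrm{sd}}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{\textsc{The phase diagram of Fortuin--Kasteleyn planar maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the phase diagram of the Fortuin--Kasteleyn model on planar maps with a fixed number of edges, for every cluster weight $q>0$ and every edge parameter $p$. The model has a local limit for each $p$. When $q\le4$, this limit has an infinite primal cluster exactly when $p$ exceeds the self-dual point $\psd$. Below that point, primal cluster volumes have exponential tails. Above it, the percolation probability behaves like $(p-\psd)^{1/2}$. When $q>4$, the self-dual point is not the threshold: it is interior to an explicit interval on which neither the primal nor the dual configuration percolates. We also obtain the off-critical asymptotics of the partition function, and the thresholds for an arbitrary vertex weight, which includes the Potts model on general planar maps. These results strengthen the sharpness theorem of Berestycki and Da Silva.
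\end{abstract}

\tableofcontents

\section{Introduction}

A planar map weighted by a model of statistical mechanics is a discrete random surface coupled to matter. The Fortuin--Kasteleyn (FK) model is a central example. It is well understood at its self-dual point, and much less so elsewhere. This paper answers the first question one asks about a percolation model: when is there an infinite cluster?

Fix $q>0$, $p\in(0,1)$ and a vertex weight $\mu>0$. A \textbf{configuration} is a rooted planar map $\mathfrak m$ with a set $\omega$ of open edges. On configurations with $k$ edges we consider the law
\begin{equation}\label{eq:law}
\PP_k(\mathfrak m,\omega)=\frac1{Z_k}\Big(\frac p{1-p}\Big)^{\mathsf o(\omega)}q^{\mathsf{cc}(\omega)}\mu^{\mathsf v(\mathfrak m)},
\end{equation}
where $\mathsf o$, $\mathsf{cc}$ and $\mathsf v$ count open edges, open components and vertices. For $\mu=1/\sqrt q$, the choice made in \cite{BDS}, this family is stable under duality and has the self-dual point $\psd=\sqrt q/(1+\sqrt q)$. For $\mu=1$ it is the $q$-state Potts model on general planar maps.

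At the self-dual point, Sheffield's bijection yields a local limit as $k\to\infty$ \cite{She,Che}. Much finer results are available there: see \cite{BDS} for $q<4$, \cite{DHPW} for $q=4$, and the scaling limits announced in \cite{OAI1,OAI2}. On the square lattice, $\psd$ is the percolation threshold for every $q\ge1$ \cite{BDC}.

Berestycki and Da Silva \cite[Theorem 1.4]{BDS} proved a first counterpart of this fact for maps. They take $q<4$, let the size be random, and give weights to open and to closed edges. If neither weight exceeds its value at the critical self-dual point, and one is strictly smaller, they show that cluster perimeters of \emph{both} colours have exponential tails. They observe that this differs from the lattice picture, and suggest that there may be no canonical local limit away from self-duality. As we shall see, their region of exponential decay lies strictly inside the domain of convergence (Remark~\ref{rk:square}), whereas large maps are governed by the boundary of that domain.

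Off-critical results for large maps concern special values of $q$. For $q=1$, the threshold on the uniform infinite planar map is $1/2$ \cite{MN}. For Bernoulli percolation on triangulations see \cite{BCM}, and \cite{Men}, where the exponent $1/2$ is obtained for site percolation. Algebraic methods treat $q=2$ and $q=3$ \cite{BBM11,AMS,BMN}. For general $q$, Bernardi and Bousquet-M\'elou \cite[Section 11]{BBM17} leave open the location of the phase transitions and their exponents. Borot, Bouttier and Guitter \cite{BBG} derived the resolvent equations used below and solved them with elliptic functions. For $q<4$ they computed the parameter at which the two cuts of the resolvents touch, which is the predicted critical point. For large $q$ on triangulations, an intermediate branched-polymer phase was predicted in \cite{ATW}.

Our main result describes the infinite-volume model for all $q$ and $p$. Let $\fK$ be the primal cluster of the root edge if that edge is open, and the dual cluster of its dual edge otherwise. Let $|\fK|$ be its number of edges.

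\begin{Thm}[Phase diagram]\label{thm:main}
Let $\mu=1/\sqrt q$. For every $q>0$ and $p\in(0,1)$, the law $\PP_k$ converges in the local topology to a law $\PP_\infty$ on infinite configurations. There are thresholds $p_\pm\in(0,1)$, with
\[
p_-=\psd=p_+\quad\text{if }q\le4,\qquad p_-<\psd<p_+\quad\text{if }q>4,
\]
such that the following holds under $\PP_\infty$.
\begin{enumerate}
\item[(i)] If $p>p_+$, there is almost surely exactly one infinite cluster, and it is primal.
\item[(ii)] If $p<p_-$, there is almost surely exactly one infinite cluster, and it is dual.
\item[(iii)] If $p_-\le p\le p_+$, all clusters are almost surely finite.
\item[(iv)] If $p<p_+$, then $\PP_\infty(\fK\text{ is primal},\,|\fK|\ge m)$ decays exponentially in $m$. The same holds for dual clusters if $p>p_-$.
\end{enumerate}
\end{Thm}

Thus the self-dual point is the percolation threshold if and only if $q\le4$, in contrast with the square lattice.

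The thresholds are explicit for every $\mu$. We define a function $\mathsf k(\nu)$ of $\nu>0$ as follows. For $q\le4$, set
\[
\theta=\frac1\pi\arccos\frac{\sqrt q}2,\qquad
J(x)=\int_0^\infty\frac{\sinh\theta y}{\theta}\,\frac{\sinh y}{(\cosh y+x)^3}\,\dd y,
\]
and
\begin{equation}\label{eq:k1}
\mathsf k(\nu)=\frac{\sin\pi\theta(1-a)}{\sin\pi\theta a},\quad\text{where $a\in(0,1)$ solves}\quad\frac{J(-\cos\pi a)}{J(\cos\pi a)}=\nu .
\end{equation}
For $q=4$, such expressions are understood as limits as $\theta\to0$. For $q>4$, set $T_*=\operatorname{arcosh}(\sqrt q/2)$, $Y(w)=\sum_{m\in\mathbb Z}\cosh^{-2}(w/2+mT_*)$, and
\begin{equation}\label{eq:k2}
\mathsf k(\nu)=\frac{\sinh(T_*-\alpha)}{\sinh\alpha},\quad\text{where $\alpha\in(0,T_*)$ solves}\quad
\frac{Y'(\alpha)\cosh(T_*-\alpha)+Y''(\alpha)\sinh(T_*-\alpha)}{Y'(\alpha)\cosh\alpha-Y''(\alpha)\sinh\alpha}=\nu .
\end{equation}
We will see that both equations have a unique solution.

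\begin{Thm}[Thresholds for every vertex weight]\label{thm:mu}
Let $q,\mu>0$, put $\nu=\sqrt q\,\mu$, and define $p_\pm$ by
\begin{equation}\label{eq:ppm}
\frac{p_+}{1-p_+}=\sqrt q\;\mathsf k(\nu),\qquad\frac{p_-}{1-p_-}=\frac{\sqrt q}{\mathsf k(1/\nu)} .
\end{equation}
Then $p_-=p_+=:p_c$ if $q\le4$, and $p_-<p_+$ if $q>4$. The local limit exists and (i)--(iv) hold, except possibly when $q\le4$, $p=p_c$ and $\nu\ne1$.
\end{Thm}

For $q<4$, the value $p_c$ is the touching point of \cite{BBG}. What we prove is that the model does reach this point, and that it is the percolation threshold. For $q=2$ and $\mu=1$, \eqref{eq:k1} gives $\cos\pi a=1/9$ and $1/(1-p_c)=(3+\sqrt5)/2$, the Ising value of \cite{BBM11}.

Our next two results give critical exponents. Let $\Theta(p)=\PP_\infty(\fK\text{ is primal and infinite})$.

\begin{Thm}[Exponent of the percolation probability]\label{thm:beta}
For all $q,\mu>0$ there is $C>0$ such that, as $p\downarrow p_+$,
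\[
\Theta(p)\sim C\,(p-p_+)^{1/2}\quad\text{if }q\le4,\qquad\Theta(p)\sim C\,(p-p_+)\quad\text{if }q>4 .
\]
\end{Thm}

\begin{Thm}[Asymptotics of the partition function]\label{thm:Z}
Let $q,\mu>0$, and assume $p\neq p_c$ if $q\le 4$. There are $C,t_c>0$ such that
\[
Z_k\sim C\,t_c^{-k}k^{-\tau},\qquad
\tau=\begin{cases}5/2&\text{if }p\notin[p_-,p_+],\\ 5/3&\text{if }q>4\text{ and }p=p_\pm,\\ 3/2&\text{if }q>4\text{ and }p_-<p<p_+.\end{cases}
\]
\end{Thm}

The same three exponents arise when a weight per block is added by hand \cite{FS,DG}. Here they are produced by the FK weights alone.

Finally, consider the free model, in which the weight in \eqref{eq:law} is multiplied by $t^k$ and $k$ is not fixed. As in \cite{BDS}, let $K^{(i)}_\ell=F_\ell^{(i)}g_\ell^{(i)}$ be the partition function for a root cluster of colour $i$ and perimeter $\ell$; the two factors are defined in Section~\ref{sec:prelim}. The exponential decay of \cite{BDS} extends to its largest possible range.

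\begin{Cor}\label{cor:K}
Let $q,\mu>0$. For every $(t,p)$ with $\sum_kZ_kt^k<\infty$, both $K^{(1)}_\ell$ and $K^{(2)}_\ell$ decay exponentially, apart from the single point $(t_c(p_c),p_c)$ when $q\le4$.
\end{Cor}

We do not analyse that single point. In particular we give no asymptotics for $Z_k$ there, and for the local limit there we rely on \cite{She,Che}, which require $\nu=1$.

Our strategy is as follows. At the radius of convergence, one of three things must happen: the gasket of one colour becomes critical, the operator describing the nesting of loops reaches spectral radius $1$, or the two cuts touch. We diagonalise the nesting operator and show that the two gaskets are never critical together. We also show that the last two events can occur only at explicit values of $p$. A connectedness argument then gives the whole diagram.

The gasket decomposition and the elliptic coordinate come from \cite{BBG}, following \cite{EK}. A similar diagonalisation appears in \cite{Bud20}, and the exploration by whole loops is that of \cite{Bud18}. The singularity analysis adapts the Drmota--Lalley--Woods method \cite[Section VII.6]{FlS} to an infinite system.

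Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:res} solves the resolvent equations. Section~\ref{sec:sing} proves Theorem~\ref{thm:Z} and Corollary~\ref{cor:K}. Section~\ref{sec:local} proves Theorems~\ref{thm:main} and~\ref{thm:mu}, and Section~\ref{sec:beta} proves Theorem~\ref{thm:beta}. The letter $c$ denotes a positive constant that may change from one occurrence to the next.

\section{Preliminaries}\label{sec:prelim}

\subsection{The gasket decomposition}

We follow \cite[Sections 2--3]{BBG}. Give colour $1$ to the vertices of $\mathfrak m$ and the open edges, and colour $2$ to the dual vertices and the duals of closed edges. Throughout, $j=3-i$. By Euler's formula, the clusters are separated by $2\mathsf{cc}+\mathsf o-\mathsf v$ loops. Set
\[
n=\sqrt q,\qquad u_1=\nu,\quad u_2=1,\qquad r=\frac{n(1-p)}p,\qquad t_1=\frac tr,\quad t_2=t .
\]
The weight $t^kZ_k\PP_k(\mathfrak m,\omega)$ is then a product of a factor $n$ per loop, $t_i$ per edge of colour $i$, and $u_i$ per vertex of colour $i$. Up to a rescaling of $t$, exchanging the colours replaces $(r,\nu)$ by $(1/r,1/\nu)$.

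In the Tutte triangulation, each coloured edge is the base of two triangles, and each loop is a ring of triangles. Every cluster is a planar map. Each of its faces is lined by a ring, whose other side is a face of a cluster of the opposite colour. A \textbf{disc} of type $(i,\ell)$ is a rooted cluster of colour $i$, called its \textbf{gasket}, whose root face has degree $\ell$ and is empty, and whose other faces are filled in this way. Let $F^{(i)}_\ell$ be the total weight of such discs, with $F^{(i)}_0=u_i$.

Let $\cF_\ell(t,u,g)$ count rooted maps with root face degree $\ell$, with weights $t$ per edge, $u$ per vertex and $g_k$ per other face of degree $k$. There are $\binom{k+\ell-1}\ell$ rings with $\ell$ triangles of colour $j$ that line a given face of degree $k$. Hence
\begin{equation}\label{eq:gasket}
F^{(i)}_\ell=\cF_\ell(t_i,u_i,g^{(i)}),\qquad g^{(i)}_k=n\sum_{\ell\ge0}\binom{k+\ell-1}{\ell}F^{(j)}_\ell .
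\end{equation}
Deleting the root edge gives Tutte's equation: for $\ell\ge1$,
\begin{equation}\label{eq:tutte}
F^{(i)}_\ell=t_i\sum_{k+k'=\ell-2}F^{(i)}_kF^{(i)}_{k'}+nt_i\sum_{k\ge1,\,k'\ge0}\binom{k+k'-1}{k'}F^{(i)}_{\ell+k-2}F^{(j)}_{k'} .
\end{equation}
Opening the root edge of a configuration into a face of degree $2$ gives
\begin{equation}\label{eq:Z}
\sum_{k\ge1}Z_kt^k=\sum_{i=1,2}\big(F^{(i)}_2/t_i-u_i^2\big).
\end{equation}

\subsection{Boltzmann maps}

Let all $g_k$ be positive, and put $G(x)=\sum_kg_kx^{k-1}$. For $R,S\ge0$, write $y=S+2\sqrt R\cos\phi$ and $\gamma_\pm=S\pm2\sqrt R$. Let $\av\cdot$ denote the average over $\phi\in[0,\pi]$. We use two known facts \cite{BDG,BG}, \cite[Section 6]{BBGb}.

\smallskip\noindent\textbf{Pointed maps.} Let $(R,S)$ be the smallest solution in $[0,\infty]^2$ of
\begin{equation}\label{eq:RS}
S=t\av{G(y)},\qquad R=tu+t\sqrt R\,\av{G(y)\cos\phi}.
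\end{equation}
Both $R$ and $S$ are power series in $(t,u,g)$ with non-negative coefficients, and
\begin{equation}\label{eq:pointed}
\partial_u\cF_\ell=\av{y^\ell},\qquad\text{that is,}\qquad\cF_\ell=\int_0^u\av{y^\ell}\big|_{\text{vertex weight }v}\,\dd v .
\end{equation}

\noindent\textbf{One-cut lemma.} Suppose that $R,S<\infty$ and that $G$ has radius of convergence larger than $\gamma_+$. Then $\cF_\ell=\int_{\gamma_-}^{\gamma_+}x^\ell\rho(x)\,\dd x$, where
\begin{equation}\label{eq:onecut}
\rho(x)=\frac{M(x)}{2\pi}\sqrt{(\gamma_+-x)(x-\gamma_-)}\ge0,\qquad M(x)=\frac1t-\Big\langle\frac{G(x)-G(y)}{x-y}\Big\rangle .
\end{equation}
The resolvent $W(x)=\sum_\ell\cF_\ell x^{-\ell-1}$ satisfies $W(x+\ii0)+W(x-\ii0)=V'(x):=x/t-G(x)$ on $(\gamma_-,\gamma_+)$.

\smallskip
An integration by parts gives
\[
M_\pm:=M(\gamma_\pm)=1/t-\av{(1\pm\cos\phi)G'(y)} .
\]
Since $\av{\cos^m\phi}\ge0$ for all $m$, we have $M_-\ge M_+\ge0$, with $M_->M_+$ if $R>0$. Moreover $M_+$ decreases strictly in $t$, $u$ and each $g_k$. The system \eqref{eq:RS} reads $\av{V'(y)}=0$ and $\sqrt R\av{V'(y)\cos\phi}=u$. For fixed $V'$, another integration by parts gives
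\begin{equation}\label{eq:diff}
\dd\av{V'(y)}=\tfrac12(M_+\dd\gamma_++M_-\dd\gamma_-),\qquad
\dd\big(\sqrt R\av{V'(y)\cos\phi}\big)=\tfrac{\sqrt R}2(M_+\dd\gamma_+-M_-\dd\gamma_-).
\end{equation}
We write $R_i,S_i,\gamma_i,M_i$ for the values of $R,S,\gamma_+,M_+$ associated with $(t_i,u_i,g^{(i)})$.

\subsection{The domain of convergence}

\begin{Lem}\label{lem:apriori}
The series $F^{(i)}_\ell$, $\ell\ge1$, have a common radius of convergence $t_c(p)\in(0,\infty)$, which is continuous in $p$. For $t\le t_c$ we have $F^{(i)}_\ell\le u_i\gamma_i^\ell$ and $\gamma_1+\gamma_2\le1$. For $t<t_c$ we have $\gamma_1+\gamma_2<1$ and $M_1,M_2>0$.
\end{Lem}

\begin{proof}
Keeping one term of \eqref{eq:tutte} gives, coefficientwise,
\begin{equation}\label{eq:compare}
F^{(i)}_\ell\ge nt_iu_jF^{(i)}_{\ell'}\quad(\ell'\ge\ell-1),\qquad F^{(i)}_1\ge nt_iu_iF^{(j)}_{\ell'} .
\end{equation}
So the radii agree. They are positive because the number of discs grows at most exponentially with the number of edges.

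Let $t<t_c$. A map has at most one more vertex than it has edges, so $\partial_u\cF_2=S^2+2R$ is finite for both colours. By \eqref{eq:pointed}, $F_\ell^{(i)}\le u_i\gamma_i^\ell$ and $(F^{(i)}_\ell)^{1/\ell}\to\gamma_i$. The double sum in \eqref{eq:tutte} converges, which forces $\gamma_1+\gamma_2\le1$. As $R_i\ge t_iu_i$, we get $t_c<\infty$. Monotone convergence extends the bounds to $t=t_c$. The strict inequalities follow because $\gamma_i$ increases, and $M_i$ decreases, strictly in each of $t_1,t_2$. Finally, $t_c$ is continuous because $t_c$ is non-decreasing and $t_c/r$ is non-increasing in $r$.
\end{proof}

We call $p$ \textbf{separated} if $\gamma_1+\gamma_2<1$ at $t=t_c(p)$.

Whenever $\gamma_1+\gamma_2<1$, we fix $\varrho_i>\gamma_i$ with $\varrho_1+\varrho_2<1$. Let $\cB$ be the Banach space of families $f=(f^{(i)}_\ell)_{i=1,2,\ \ell\ge1}$ with norm $\sum|f^{(i)}_\ell|\varrho_i^{-\ell}$. Replacing $F^{(j)}_\ell$ by $f^{(j)}_\ell$ for $\ell\ge1$ in \eqref{eq:gasket} gives
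\[
G^{(i)}(x)=\frac{nu_j}{1-x}+n\sum_{\ell\ge1}\frac{f^{(j)}_\ell}{(1-x)^{\ell+1}},
\]
which is analytic in $f\in\cB$ and in $|x|<1-\varrho_j$. Thus \eqref{eq:gasket} is a fixed point equation $F=\Phi(t,F)$ in $\cB$, where $\Phi$ is a power series with non-negative coefficients. The \textbf{nesting operator} $\cL$ is the matrix of partial derivatives of $\Phi$ with respect to $f$ at $(t,F)$. Its entries between opposite colours are positive, and the others vanish.

\section{Solution to the resolvent equations}\label{sec:res}

In this section $t\le t_c$ and $\gamma_1+\gamma_2<1$. We put both colours on one line by setting $z=x$ for colour $1$ and $z=1-x$ for colour $2$. The cuts become $I_1=[e_1,e_2]$ and $I_2=[e_3,e_4]$, with $e_2=\gamma_1<1-\gamma_2=e_3$. Let $\rho_i$ be the densities in the variable $z$, and put $W_i(z)=\int\rho_i(x)(z-x)^{-1}\dd x$ and $\lambda_i=1/t_i$. Note that $r=\lambda_1/\lambda_2$. We have $G^{(1)}(z)=-nW_2(z)$ and $G^{(2)}(1-z)=nW_1(z)$. Writing $W^\pm$ for boundary values, the one-cut lemma gives
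\begin{equation}\label{eq:res}
W_1^++W_1^--nW_2=\lambda_1z\ \text{ on }I_1,\qquad W_2^++W_2^--nW_1=\lambda_2(z-1)\ \text{ on }I_2 .
\end{equation}

\subsection{Diagonalising the nesting operator}

The complement of $I_1\cup I_2$ in the Riemann sphere is conformally a cylinder $\{0<\Re w<T\}/2\pi\ii\mathbb Z$. We let $w=0,\ \ii\pi,\ T+\ii\pi,\ T$ correspond to $e_1,e_2,e_3,e_4$. Then $z=\infty$ corresponds to some $\alpha\in(0,T)$, and we put $\beta=T-\alpha$. Exchanging the colours exchanges $w$ with $T-w$, and $\alpha$ with $\beta$.

By reflection, $z(w)$ is an even elliptic function with periods $2T$ and $2\pi\ii$. Its poles are at $\pm\alpha$, with residues $\pm\mathsf c$, where $\mathsf c>0$. Up to a constant it therefore equals $\frac{\mathsf c}2\sum_{k\in\mathbb Z}\big(\coth\frac{w-\alpha+2kT}2-\coth\frac{w+\alpha+2kT}2\big)$. Expanding,
\begin{equation}\label{eq:z}
z=\mathrm{const}-2\mathsf c\sum_{m\ge1}\frac{\sinh m\beta}{\sinh mT}\cosh mw,\qquad|\Re w|<\alpha .
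\end{equation}
A function holomorphic off $I_1$ is even about $w=T$, so it is a series in the functions $\cosh m(T-w)$. Likewise, a function holomorphic off $I_2$ is a series in the functions $\cosh mw$. The two boundary values of $\cosh m(T-w)$ on $I_1$ add up to $2\cosh(mT)\cosh mw$.

To $f\in\cB$ we associate the transforms
\[
U_1(z)=\sum_{\ell\ge1}\frac{f^{(1)}_\ell}{\ell z^\ell},\qquad U_2(z)=\sum_{\ell\ge1}\frac{f^{(2)}_\ell}{\ell(1-z)^\ell}.
\]

\begin{Prop}\label{prop:L}
The operator $\cL$ is compact on $\cB$, and the transforms of $\cL f$ are holomorphic off the respective cuts. If $U_1=\sum c_m\cosh m(T-w)$ and $U_2=\sum d_m\cosh mw$, then $\cL$ acts by
\begin{equation}\label{eq:Lmodes}
(c_m,d_m)\longmapsto\frac n{2\cosh mT}\,(d_m,c_m),\qquad m\ge1 .
\end{equation}
Its spectral radius is $\Lambda=n/(2\cosh T)$. We have $\Lambda\le1$, and $\Lambda<1$ if $t<t_c$.
\end{Prop}

\begin{proof}
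Let $t<t_c$ and differentiate the one-cut lemma in the direction $f$. The variation of the resolvent is $O(x^{-2})$ at infinity and has at most inverse square-root singularities at the endpoints. Integrating once, we see that the transform $\widetilde U_i$ of $\cL f$ is bounded and holomorphic off $I_i$, vanishes at infinity, and satisfies
\[
\widetilde U_i^++\widetilde U_i^-=nU_j+\mathrm{const}\quad\text{on }I_i .
\]
These properties determine $\widetilde U_i$ by a Cauchy integral that is continuous in the endpoints. By monotone convergence they persist at $t=t_c$.

The Cauchy integral bounds $\cL f$ in the norm with any radii $\varrho_i'\in(\gamma_i,\varrho_i)$, so $\cL$ is compact. Comparing coefficients gives \eqref{eq:Lmodes}. Hence the non-zero eigenvalues are $\pm n/(2\cosh mT)$, $m\ge1$.

The operator $\cL$ is compact, positive and irreducible. By the Perron--Frobenius theorem for such operators \cite[Section V.5]{Sch}, $\Lambda$ is a simple eigenvalue with strictly positive right and left eigenvectors. Call the left one $\varpi$. For $t<t_c$, applying $\varpi$ to $\partial_tF=\partial_t\Phi+\cL\partial_tF$ gives $\Lambda<1$. The endpoints are left-continuous in $t$, so $\Lambda\le1$ at $t_c$.
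\end{proof}

\subsection{The case $\Lambda<1$}

Here $D_m:=4\cosh^2mT-n^2$ is positive for all $m\ge1$. Define
\begin{align*}
E(x)&=\sum_{m\ge1}(-1)^{m-1}m\,\frac{\sinh mx}{D_m},& H(x)&=\sum_{m\ge1}(-1)^{m-1}m\,\frac{2\cosh mT\sinh mx}{D_m},\\
Q&=\sum_{m\ge1}m\,\frac{\sinh m\alpha\sinh m\beta}{D_m\sinh mT},& P(x)&=\sum_{m\ge1}m\,\frac{2\cosh mT\sinh^2mx}{D_m\sinh mT}.
\end{align*}
Let $H_0$ be the function $H$ with $n$ replaced by $0$.

\begin{Lem}\label{lem:fourier}
If $\Lambda<1$, then $M_1$ and $M_2$ are positive multiples of $rH(\beta)-nE(\alpha)$ and $H(\alpha)-rnE(\beta)$ respectively. Moreover,
\begin{equation}\label{eq:mass}
\nu=\frac{rP(\beta)-nQ}{P(\alpha)-rnQ}.
\end{equation}
\end{Lem}

\begin{proof}
Write $W_1=\sum c_m\cosh m(T-w)$ and $W_2=\sum d_m\cosh mw$. By \eqref{eq:res} and \eqref{eq:z}, for $m\ge1$,
\[
2\cosh(mT)c_m-nd_m=-2\mathsf c\lambda_1\frac{\sinh m\beta}{\sinh mT},\qquad 2\cosh(mT)d_m-nc_m=2\mathsf c\lambda_2\frac{\sinh m\alpha}{\sinh mT}.
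\]
The upper side of $I_1$ is $w=-\ii\phi$ with $\phi\in[0,\pi]$, and $\pi\rho_1=-\Im W_1$ there. Solving the system gives
\[
\pi\rho_1=2\mathsf c\lambda_2\sum_{m\ge1}\frac{2r\cosh mT\sinh m\beta-n\sinh m\alpha}{D_m}\,\sin m\phi .
\]
By \eqref{eq:onecut}, $M_1$ is a positive multiple of $-\partial_\phi\rho_1$ at $\phi=\pi$. Integrating $\rho_1$ against $\dd z$, computed from \eqref{eq:z}, gives $u_1=2\mathsf c^2\lambda_2(rP(\beta)-nQ)$. Colour $2$ is symmetric.
\end{proof}

\begin{Prop}[The gaskets are not both critical]\label{prop:noncoex}
If $\Lambda<1$, then $M_1$ and $M_2$ do not both vanish.
\end{Prop}

\begin{proof}
If they did, $\alpha$ would be a zero of
\[
\mathcal D(x)=H(x)H(T-x)-n^2E(x)E(T-x).
\]
We show that $\mathcal D$ is elliptic and locate its zeros. The function $E$ is holomorphic for $|\Re x|<2T$. Put $\mathsf S(x)=1/(4\cosh^2\frac x2)$, which equals $\sum_{m\ge1}(-1)^{m-1}me^{-mx}$ for $\Re x>0$. Since $2\cosh(mT)/D_m=e^{-mT}+O(e^{-3mT})$, the difference
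\[
H(x)-\tfrac12\big(\mathsf S(T-x)-\mathsf S(T+x)\big)
\]
is holomorphic for $|\Re x|<3T$. Using this continuation and the evenness of $\mathsf S$, we get
\[
E(T+x)-E(T-x)=H(x),\qquad H(T+x)-H(T-x)=n^2E(x).
\]
As $E$ and $H$ are odd, it follows that $\mathcal D$ is odd. Also $\mathcal D(T-x)=\mathcal D(x)$, so $\mathcal D(x+T)=-\mathcal D(x)$. Hence $\mathcal D$ is elliptic with periods $2T$ and $2\pi\ii$.

Its only possible poles are $\ii\pi$ and $T+\ii\pi$. At $x=\ii\pi$, the factor $H(T-x)$ has a double pole. The factor $H(x)$ has a zero there, which is simple because
\[
H'(\ii\pi)=-\sum_{m\ge1}2m^2\cosh(mT)/D_m<0 .
\]
So $\mathcal D$ has exactly two simple poles in a period cell, and therefore exactly two zeros. These are $0$ and $T$, and $\alpha$ is neither.
\end{proof}

\subsection{The case $\Lambda=1$}

This case requires $q>4$ and $T=T_*$.

\begin{Prop}\label{prop:N}
Let $q>4$. The equation in \eqref{eq:k2} has a unique solution, and $p_-<p_+$. If $\Lambda=1$, then $p\in[p_-,p_+]$; in that case $M_1=0$ if and only if $p=p_+$, and $M_2=0$ if and only if $p=p_-$.
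\end{Prop}

\begin{proof}
Assume $\Lambda=1$. Since $n\ne2$, \eqref{eq:res} has a solution $(L_1,L_2)$ made of affine functions. Both $(W_1-L_1,W_2-L_2)$ and $(\chi_1,\chi_2):=(\cosh(T-w),\cosh w)$ solve the homogeneous version of \eqref{eq:res}.

Their determinant changes sign across both cuts, is locally bounded, and is $O(z)$ at infinity. After division by $\prod_k(z-e_k)^{1/2}$ it is entire and tends to $0$. So it vanishes, and $(W_1-L_1)/\chi_1=(W_2-L_2)/\chi_2$. This common ratio has no cut. It has no finite pole, since $\chi_1$ and $\chi_2$ have no common zero. It is therefore affine.

Comparing slopes at infinity gives $W_i=L_i+\kappa(z-z_0)\chi_i$, with $\lambda_1=2\kappa\sinh T\sinh\alpha$ and $\lambda_2=2\kappa\sinh T\sinh\beta$. With $\phi=|\Im w|\in[0,\pi]$, we obtain
\begin{equation}\label{eq:Nsol}
r=\frac{\sinh\alpha}{\sinh\beta},\qquad\pi\rho_1=\kappa\sinh T\,(z_0-z)\sin\phi,\qquad\pi\rho_2=\kappa\sinh T\,(z-z_0)\sin\phi .
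\end{equation}
Positivity forces $z_0\in[e_2,e_3]$, that is, $z_0=z(\xi+\ii\pi)$ for some $\xi\in[0,T_*]$. Moreover, $M_1=0$ exactly when $\xi=0$, and $M_2=0$ exactly when $\xi=T_*$.

The ratio of the masses is
\[
\nu=\mathsf V(\alpha,\xi):=\int_{I_1}(z_0-z)\sin\phi\,\dd z\Big/\int_{I_2}(z-z_0)\sin\phi\,\dd z .
\]
It depends only on $(\alpha,\xi)$, since $T_*$ and $\alpha$ determine $z(w)$ up to an affine map. For fixed $\alpha$ it has positive derivative in $z_0$, so it increases strictly with $\xi$.

Now fix $\xi$. Let $Y_\xi$ be an even elliptic function of order $2$ with poles at $\pm(\xi+\ii\pi)$, real on the real axis and chosen independently of $\alpha$. Then $z-z_0=\mathrm{const}/(Y_\xi-Y_\xi(\alpha))$, and the two integrals are proportional to
\[
\int_{Y_\xi(I_i)}\frac{\sin\phi\;\dd Y}{|Y-Y_\xi(\alpha)|^3},\qquad i=1,2 .
\]
As $\alpha$ goes from $0$ to $T_*$, the point $Y_\xi(\alpha)$ crosses the gap from $Y_\xi(I_1)$ to $Y_\xi(I_2)$. Hence $\partial_\alpha\mathsf V<0$, and $\mathsf V$ decreases from $\infty$ to $0$. Thus $\mathsf V(\alpha,\xi)=\nu$ defines $\alpha$ as a strictly increasing function of $\xi$. By \eqref{eq:Nsol}, $p$ is then a strictly decreasing function of $\xi$.

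It remains to identify the two ends. For $\xi=0$ we may take $Y_0=Y$. The mass $u_i$ is the coefficient of $1/z$ in $\kappa(z-z_0)\chi_i$, and $1/(z-z_0)$ is an affine function of $Y$. So the masses are proportional to
\[
\partial_Y^2\chi_i=(\chi_i''Y'-\chi_i'Y'')/Y'^3\quad\text{at }w=\alpha .
\]
Hence $\mathsf V(\alpha,0)=\nu$ is the equation in \eqref{eq:k2}, and $\xi=0$ corresponds to $p_+$. By symmetry, $\xi=T_*$ corresponds to $p_-$.
\end{proof}

\subsection{When the cuts nearly touch}

Let $q\le4$, so that $\Lambda<1$ automatically. Put $\mathsf s(x)=\sin(\pi\theta x)/\theta$ and
\[
r_0(a)=\frac{\mathsf s(a)}{\mathsf s(1-a)},\qquad\nu_0(a)=\frac{J(-\cos\pi a)}{J(\cos\pi a)},\qquad
\delta=\begin{cases}e^{-\pi^2(1-2\theta)/T}&\text{if }\theta>0,\\ T^{-2}e^{-\pi^2/T}&\text{if }\theta=0.\end{cases}
\]
We have $r_0'>0$ and $\nu_0'<0$, and $\nu_0$ maps $(0,1)$ onto $(0,\infty)$. So the equation in \eqref{eq:k1} has a unique solution $a_c$. The symmetry $a\mapsto1-a$ gives $\mathsf k(1/\nu)=1/\mathsf k(\nu)$. Hence $p_-=p_+=p_c$, and $p_c$ corresponds to $r=r_0(a_c)$.

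\begin{Lem}\label{lem:smallT}
Consider a sequence of parameters along which $T\to0$ and $a:=\alpha/T$ converges in $(0,1)$. There are $c_1,c_2,c_3>0$, depending only on $q$ and on the limit of $a$, such that:
\begin{enumerate}
\item[(i)] $r=r_0(a)+O(\delta)$, and $r_0(a)-r\sim c_1\delta$ if $M_1=0$ along the sequence;
\item[(ii)] $\nu=\nu_0(a)+c_2\,(r-r_0(a))+o(\delta)$;
\item[(iii)] $H_0(\beta)/H(\beta)\sim c_3\sqrt\delta$.
\end{enumerate}
\end{Lem}

\begin{proof}
We have $1/D_m=\sum_{k\ge1}\frac{\sin2\pi k\theta}{\sin2\pi\theta}e^{-2kmT}$, so $E(x)=\frac12\sum_{k\in\mathbb Z}\frac{\sin2\pi k\theta}{\sin2\pi\theta}\mathsf S(2kT-x)$. The Fourier transform of $\mathsf S$ is $\pi\zeta/\sinh\pi\zeta$. Put $\sigma(x)=x/\sinh(\pi^2x/T)$. Poisson summation and the identity $H(x)=E(T+x)-E(T-x)$ give
\begin{align*}
nE(sT)&=\frac{\pi^2}{4T^2\sin\pi\theta}\sum_{k\in\mathbb Z}\sigma(k+\theta)\sin\pi(k+\theta)s,\\
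H(sT)&=\frac{\pi^2}{4T^2\sin\pi\theta}\sum_{k\in\mathbb Z}(-1)^k\sigma(k+\theta)\sin\pi(k+\theta)s .
\end{align*}
For $\theta>0$, the two leading terms are $k=0$ and $k=-1$. For $\theta=0$, each summand divided by $\sin\pi\theta$ is replaced by $1/\pi$ times its derivative in $\theta$, and the leading terms are $k=0$ and $k=\pm1$. In both cases, locally uniformly in $|\Re s|<1$,
\begin{equation}\label{eq:EH}
\frac{nE(sT)}{N_T}=\mathsf s(s)-c\delta\sin\pi(1-\theta)s+o(\delta),\qquad
\frac{H(sT)}{N_T}=\mathsf s(s)+c\delta\sin\pi(1-\theta)s+o(\delta).
\end{equation}
Here $N_T\sim cT^{-2}e^{-\pi^2\theta/T}$ if $\theta>0$, and $N_T\sim c/T$ if $\theta=0$.

Since $M_1,M_2\ge0$, Lemma~\ref{lem:fourier} gives $nE(\alpha)/H(\beta)\le r\le H(\alpha)/(nE(\beta))$, with equality on the left if $M_1=0$. This proves (i). Taking $\theta=1/2$ in the series for $H$ gives $H_0(\beta)\sim cT^{-2}e^{-\pi^2/2T}$, which proves (iii).

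For (ii), put $b=1-a$. Then $T^2(r_0(a)P(\beta)-nQ)=T\sum_{m\ge1}\Psi(mT)$, where
\[
\Psi(y)=\frac{2r_0(a)\cosh y\sinh by-n\sinh ay}{4\cosh^2y-n^2}\cdot\frac{y\sinh by}{\sinh y}.
\]
Expanding shows that the first factor equals $\frac1{2\sin\pi\theta b}\Im\frac{\sinh b(y-\ii\pi\theta)}{\sinh(y-\ii\pi\theta)}$ for real $y$. We use the classical formula
\[
\frac{\sinh by}{\sinh y}=\sin\pi b\int_0^\infty\frac{\cos xy}{\cosh\pi x+\cos\pi b}\,\dd x .
\]
It shows that the two factors of $\Psi$ are the sine transforms of
\[
\frac{\sin\pi b}{2\sin\pi\theta b}\cdot\frac{\sinh\pi\theta x}{\cosh\pi x+\cos\pi b}\qquad\text{and}\qquad\frac{\pi\sin\pi b\,\sinh\pi x}{(\cosh\pi x+\cos\pi b)^2}.
\]
In particular $\Psi$ is even, vanishes at $0$, and is holomorphic for $|\Im y|\le\pi/2$, where it decays exponentially. By Poisson summation, the Riemann sum differs from $\int_0^\infty\Psi$ by $O(e^{-\pi^2/T})=o(\delta)$. Parseval's formula evaluates this integral. Treating colour $2$ symmetrically, we get
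\begin{align*}
T^2(r_0(a)P(\beta)-nQ)&=\frac{\pi\sin^2\pi a}{4\mathsf s(b)}J(-\cos\pi a)+o(\delta),\\
T^2(P(\alpha)-r_0(a)nQ)&=\frac{\pi\sin^2\pi a}{4\mathsf s(b)}J(\cos\pi a)+o(\delta).
\end{align*}
Finally, $T^2P(\beta)$ and $T^2Q$ are Riemann sums with positive finite limits. So (ii) follows from \eqref{eq:mass} and (i).
\end{proof}

\begin{Cor}\label{cor:touch}
If $p$ is not separated, then $q\le4$ and $p=p_c$.
\end{Cor}

\begin{proof}
Let $t\uparrow t_c$. The cuts converge to two non-degenerate intervals with a common endpoint. Thus $T\to0$, and $\Lambda\le1$ forces $n\le2$. The ratio $\alpha/T$ is the harmonic measure of $I_2$ seen from infinity, so it stays away from $0$ and $1$. By Lemma~\ref{lem:smallT}, each of its limit points $a$ satisfies $\nu=\nu_0(a)$ and $r=r_0(a)$.
\end{proof}

\section{Singularity analysis and the critical curve}\label{sec:sing}

\subsection{Local structure at a separated point}

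Fix a separated $p_0$, and write $t_c=t_c(p_0)$ and $F_c=F(t_c)$. For a gasket with endpoints $\gamma_\pm$, define $h^0_\ell=\partial_{\gamma_+}\av{y^\ell}$, which is positive for $\ell\ge1$. Equivalently,
\begin{equation}\label{eq:h0}
\sum_{\ell\ge1}h^0_\ell x^{-\ell-1}=\tfrac12(x-\gamma_+)^{-3/2}(x-\gamma_-)^{-1/2}.
\end{equation}
We view $h^0$ as an element of $\cB$ that vanishes on the other colour.

\begin{Lem}[One gasket]\label{lem:one}
Let $0\le f_0\le F_c$, and let $M_+$ refer to the gasket of colour $i$ with weights computed from $f_0$. Consider $(t,p,f)$ near the base point $(t_c,p_0,f_0)$.
\begin{enumerate}
\item[(a)] If $M_+>0$, the series $\Phi^{(i)}$, $R$ and $S$ converge and are analytic.
\item[(b)] If $M_+=0$, there are analytic functions $\Delta,\mathcal A,\mathcal C$ such that, for non-negative data with $R,S<\infty$,
\[
\Delta\ge0\qquad\text{and}\qquad\Phi^{(i)}=\mathcal A+\Delta^{3/2}\mathcal C .
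\]
At the base point, $\Delta=0$, the derivatives of $\Delta$ in $t$ and in each $f^{(j)}_\ell$ are negative, and $\mathcal C=c\,h^0$. Moreover $\gamma_\pm$ are analytic in $(\eta,t,p,f)$, where $\eta=\sqrt\Delta$. We have $M_+\asymp\eta$, and $\partial_\eta\gamma_+<0=\partial_\eta\gamma_-$ at the base point.
\end{enumerate}
\end{Lem}

\begin{proof}
Let the vertex weight $v$ vary in $[0,u_i]$. By \eqref{eq:diff}, the system \eqref{eq:RS} has Jacobian determinant $t_i^2M_+M_-$ in the variables $(R,S)$. At the base point this is positive for $v<u_i$, and also for $v=u_i$ in case (a). Then (a) follows from the implicit function theorem and \eqref{eq:pointed}.

In case (b) we have $M_->0$. So near $v=u_i$ we can solve \eqref{eq:RS} for $\gamma_-$ and $v$ as analytic functions of $(\gamma_+,t,p,f)$. By \eqref{eq:diff},
\[
\partial_{\gamma_+}v=\sqrt R\,M_+,\qquad\partial_{\gamma_+}\gamma_-=-M_+/M_- .
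\]
Both vanish at the base point, where $\partial^2_{\gamma_+}v=-\frac{\sqrt R}2\av{(1+\cos\phi)^2G''(y)}<0$. The Morse lemma gives an analytic critical value $v_c(t,p,f)$, and expresses $\gamma_\pm$ analytically in $\sqrt{v_c-v}$. The smallest solution of \eqref{eq:RS} is continuous in $v$. It therefore follows the branch on which $M_+\ge0$, and it is finite only for $v\le v_c$.

Put $\Delta=v_c-u_i$. In \eqref{eq:pointed}, the part of $\av{y^\ell}$ that is odd in $\sqrt{v_c-v}$ starts with $-c\,h^0_\ell\sqrt{v_c-v}$. Integrating in $v$ gives the stated form of $\Phi^{(i)}$.

Finally, by \eqref{eq:diff}, a variation $\dot V'$ of $V'$ changes $v_c$ by $\sqrt R\av{(1+\cos\phi)\dot V'(y)}$. This is negative when $t$ or any $g_k$ increases.
\end{proof}

Suppose that $M_1,M_2>0$ and $\Lambda<1$ at $t_c$. Then the implicit function theorem would continue $F$ analytically through $t_c$, contradicting Pringsheim's theorem. By Propositions~\ref{prop:noncoex} and~\ref{prop:N}, at most one $M_i$ vanishes. So exactly one of the following cases holds at $t_c$. In each we define a strictly positive vector $h\in\cB$ and an exponent $\tau$.
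\begin{center}
\begin{tabular}{llll}
(G)&one $M_i$ vanishes, $\Lambda<1$;&$h=(1-\cL)^{-1}h^0$;&$\tau=5/2$.\\
(N)&$M_1,M_2>0$, $\Lambda=1$;&$h=\cL h$;&$\tau=3/2$.\\
(GN)&one $M_i$ vanishes, $\Lambda=1$;&$h=\cL h$;&$\tau=5/3$.
\end{tabular}
\end{center}
Here $h^0$ belongs to the colour with $M_i=0$.

\begin{Prop}\label{prop:local}
The set of separated $p$ is open. On it, the values of $R_i,S_i,M_i$ and $\Lambda$ at $t_c(p)$ are continuous in $p$. For each separated $p$,
\begin{equation}\label{eq:coef}
t_c^k\,k^\tau\,[t^k]F\longrightarrow c\,h\quad\text{in }\cB .
\end{equation}
\end{Prop}

\begin{proof}
\textbf{Step 1: parametrising the solutions.} In cases (G) and (GN), absorb the other colour into $\mathcal A$. Near $(t_c,p_0,F_c)$, the fixed point equation becomes
\[
f=\mathcal A(t,p,f)+\eta^3\mathcal C(t,p,f),\qquad\Delta(t,p,f)=\eta^2,\qquad\eta\ge0 .
\]
In case (N) we use instead $f=\Phi(t,p,f)$ and $\varpi(F_c-f)=\eta\in\mathbb R$.

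The linearisation of the first equation is $(1-\cL)\dot f-\dot t\,\partial_t\Phi=0$. Its solutions form a line, spanned by $(\dot t,\dot f)=(1,(1-\cL)^{-1}\partial_t\Phi)$ if $\Lambda<1$, and by $(0,h)$ if $\Lambda=1$. This vector is non-negative, so the linearisation of the second equation does not vanish on it. By the Fredholm alternative, the full linearisation is invertible. Hence the nearby solutions are given by analytic functions $t(\eta,p)$ and $f(\eta,p)$.

We now expand at $p=p_0$. In case (G), the first equation alone makes $f$ an analytic function of $(t,\eta^3)$. So, for some analytic $f_*$,
\[
t=t_c-c\eta^2+O(\eta^3),\qquad f=f_*(t)+c\eta^3h+O(\eta^4).
\]
In case (N), normalise $\varpi(h)=1$. Apply $\varpi$ at order $\eta^2$ and use $\varpi(\partial_f^2\Phi[h,h])>0$. This gives
\[
t=t_c-c\eta^2+O(\eta^3),\qquad f=F_c-\eta h+O(\eta^2).
\]
In case (GN), at order $\eta^2$ we find that $t$ does not move, and that $f$ moves along $-h$. Applying $\varpi$ at order $\eta^3$ and using $\varpi(\mathcal C)>0$, we get
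\[
t=t_c-c\eta^3+O(\eta^4),\qquad f=F_c-c\eta^2h+O(\eta^3).
\]
In all cases, the generating function $F(t)$ for $t<t_c$ corresponds to $\eta>0$.

\textbf{Step 2: continuity.} Fix a small $\eta_0>0$. There is $\epsilon>0$ such that $t(\eta,p)<t_c-\epsilon$ whenever $p$ is near $p_0$ and $\eta$ is admissible with $|\eta|=\eta_0$. At $t=t_c-\epsilon$, the quantities $F,R_i,S_i$ are continuous in $p$, because this point is interior to the domain of convergence. So they correspond to some $|\eta|<\eta_0$ for $p$ near $p_0$.

As $t$ increases from there to $t_c(p)$, they move continuously and cannot reach $|\eta|=\eta_0$. Since $t_c(p)$ is continuous and $\eta_0$ is arbitrary, the first two claims follow.

\textbf{Step 3: no other dominant singularity.} Let $|t|=t_c$ with $t\ne t_c$, and put $f=F(t)$. All the high-order coefficients of each $F_\ell^{(i)}$ are positive, so $|f|<F_c$ in every coordinate. Hence Lemma~\ref{lem:one}(a) applies to both colours at $(t_c,|f|)$, and $\Phi$ is analytic near $(t,f)$.

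Entrywise, $|\partial_f\Phi(t,f)|\le\cL':=\partial_f\Phi(t_c,|f|)$. The non-zero entries of $\cL'$ are strictly smaller than those of $\cL$. Pairing the Perron eigenvector of $\cL'$ with $\varpi$ shows that $\cL'$ has spectral radius less than $\Lambda\le1$. So the implicit function theorem continues $F$ analytically through $t$.

Inverting the expansions of Step 1, we see that $F$ continues to a $\Delta$-domain in the sense of \cite{FlS}. Its leading singular term is $c(t_c-t)^{3/2}h$, $-c(t_c-t)^{1/2}h$ or $-c(t_c-t)^{2/3}h$ respectively. The transfer theorem \cite[Section VI.3]{FlS}, whose contour proof applies to $\cB$-valued functions, gives \eqref{eq:coef}.
\end{proof}

\subsection{Identification of the phases}

\begin{Prop}\label{prop:phases}
At $t=t_c(p)$, the following holds.
\begin{enumerate}
\item[(i)] If $p>p_+$, we are in case (G) with $M_1=0$. If $p<p_-$, we are in case (G) with $M_2=0$.
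\item[(ii)] Let $q>4$. We are in case (N) for $p_-<p<p_+$. We are in case (GN) for $p=p_+$, with $M_1=0$, and for $p=p_-$, with $M_2=0$.
\item[(iii)] If $q\le4$, then $p_c$ is not separated.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\mathsf G_i$ and $\mathsf N$ be the sets of separated $p$ for which $M_i=0$ and $\Lambda=1$ respectively. They cover the set of separated $p$, and they are closed in it by Proposition~\ref{prop:local}. We know that $\mathsf G_1\cap\mathsf G_2=\emptyset$ and $\mathsf N\subset[p_-,p_+]$. By Corollary~\ref{cor:touch} and connectedness, each of $(0,p_-)$ and $(p_+,1)$ is contained in a single $\mathsf G_i$.

We claim that $p\notin\mathsf G_2$ when $p$ is near $1$. As $p\to1$ we have $t_2/t_1\to0$. The weight $t_1$ is bounded above because $t_1u_1\le R_1\le1$. It is bounded below because the series converge when $t_1$ and $t_2$ are both small. So $t_2\to0$. From \eqref{eq:onecut},
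\begin{equation}\label{eq:M1}
M^{(1)}(z)=\lambda_1-n\int_{I_2}\frac{\rho_2(x)\,\dd x}{(x-z)\sqrt{(x-e_1)(x-e_2)}},
\end{equation}
and symmetrically for colour $2$. In particular $M^{(1)}\le\lambda_1$ on $I_1$, so $0\le W_1\le\lambda_1\sqrt{R_1}$ on $[e_2,\infty)$.

Thus $G^{(2)}$ stays bounded on its cut, and \eqref{eq:RS} gives $\gamma_2\to0$. Next, $M_1\ge0$ and \eqref{eq:M1} show that $e_4-e_2$ stays bounded below. Hence so does $e_3-e_2$. Therefore $M_2\ge\lambda_2-nu_1/(e_3-e_2)^2>0$ for $p$ near $1$, as claimed.

So $(p_+,1)\subset\mathsf G_1$, and symmetrically $(0,p_-)\subset\mathsf G_2$. This is (i). If $q\le4$ and $p_c$ were separated, it would lie in both $\mathsf G_1$ and $\mathsf G_2$. This proves (iii).

If $q>4$, every $p$ is separated, so $p_+\in\mathsf G_1$ and $p_-\in\mathsf G_2$. On $(p_-,p_+)$ the three sets are disjoint, by Proposition~\ref{prop:N}. So one of them contains this interval, and hence its closure. That set meets both $\mathsf G_1$ and $\mathsf G_2$, so it is $\mathsf N$.
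\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z} and Corollary~\ref{cor:K}]
The theorem follows from \eqref{eq:Z}, \eqref{eq:coef} and Proposition~\ref{prop:phases}. For the corollary, the series \eqref{eq:Z} is finite exactly when $t\le t_c$. Away from the excluded point we have $\gamma_1+\gamma_2<1$. Then $F^{(i)}_\ell g^{(i)}_\ell\le c\,(\varrho_i/(1-\varrho_j))^\ell$, which decays exponentially.
\end{proof}

\begin{Rk}\label{rk:square}
The region in \cite[Theorem 1.4]{BDS} is, for $q<4$ and $\nu=1$, the square $t_1,t_2\le t_c(\psd)$. Away from its upper corner, strict monotonicity gives $\gamma_1+\gamma_2<1$ and $M_1,M_2>0$, while $\Lambda<1$. So this square meets the critical curve $t=t_c(p)$ only at that corner.
\end{Rk}

\section{The local limit and its infinite cluster}\label{sec:local}

Let $p$ be separated and let $t=t_c(p)$. Normalise $h$ so that $c=1$ in \eqref{eq:coef}, and set $h^{(i)}_0=0$. Put $\mathsf a_k=t_c^{-k}k^{-\tau}$ and $\zeta=\sum_ih^{(i)}_2/t_i$, so that $Z_k\sim\zeta\,\mathsf a_k$.

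\begin{Prop}\label{prop:limit}
The laws $\PP_k$ converge locally to a law $\PP_\infty$. Under $\PP_\infty$, all vertex degrees, face degrees and loop lengths are finite, and there is at most one infinite cluster. Moreover,
\begin{equation}\label{eq:Theta}
\PP_\infty(\fK\text{ has colour $i$ and is infinite})=\frac{(h-\cL h)^{(i)}_2}{t_i\,\zeta}.
\end{equation}
\end{Prop}

\begin{proof}
\textbf{Step 1: the exploration.} Open the root edge into a hole of type $(i,2)$. At each step, choose the oldest edge on the boundary of a hole and reveal what lies behind it. As in \eqref{eq:tutte}, this is either another boundary edge or a whole ring, and the hole is replaced by two holes.

Let $\mathfrak e$ be a possible outcome of the first $m$ steps. The configurations compatible with $\mathfrak e$ have generating function $w_{\mathfrak e}(t)\prod_{\mathsf H}F_{\mathsf H}(t)$. Here $w_{\mathfrak e}$ is a monomial and the product runs over the holes. Since $\tau>1$, \eqref{eq:coef} gives
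\begin{equation}\label{eq:explore}
\PP_k(\mathfrak e)\longrightarrow\frac{w_{\mathfrak e}(t_c)}\zeta\sum_{\mathsf H}h_{\mathsf H}\prod_{\mathsf H'\ne\mathsf H}F_{\mathsf H'}(t_c).
\end{equation}

We check that no mass is lost. For fixed $\ell$, the right-hand side of \eqref{eq:tutte} is a continuous quadratic polynomial on $\cB$, because $\binom{k+k'-1}{k'}\varrho_i^k\varrho_j^{k'}\le1$. Extracting coefficients and using the convergence in norm in \eqref{eq:coef}, we see that $h$ satisfies the linearisation of \eqref{eq:tutte} at $F_c$. So the limits in \eqref{eq:explore}, summed over the outcomes of one more step, add up to the limit for $\mathfrak e$. The exploration therefore converges in law.

In the limit, all rings are finite. The term $\mathsf H$ in \eqref{eq:explore} is the probability that $\mathfrak e$ occurs and all other holes are filled by finite discs. So exactly one hole has an infinite filling. Two infinite clusters would be separated by a finite loop with infinite parts on both sides, which is therefore impossible.

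\textbf{Step 2: degrees.} Every boundary edge is eventually chosen. So Step 1 gives convergence of the part of the Tutte triangulation within any fixed dual distance of the root. To deduce local convergence, it remains to control degrees.

Choose a second corner at the root vertex and split the vertex along the two corners. Join the two halves by an open edge and root the map at that edge. This operation is injective and multiplies the weight in \eqref{eq:law} by $\mu p/(1-p)$. Hence
\[
\mathbb E_k[\text{degree of the root vertex}]\le\frac{1-p}{\mu p}\,\frac{Z_{k+1}}{Z_k}=O(1).
\]
By duality, the same kind of bound holds for the root face. Reversing the root edge, or turning it around its origin, preserves $\PP_k$. So all degrees in the limit are finite, and local convergence follows.

\textbf{Step 3: finite clusters.} Formula \eqref{eq:explore} also applies when $\mathfrak e$ consists of a given finite root cluster together with all its rings. Summing over these amounts to differentiating \eqref{eq:gasket} in the direction $h$. Thus
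\begin{equation}\label{eq:finite}
\PP_\infty(\fK\text{ has colour $i$ and is finite})=(\cL h)^{(i)}_2/(t_i\zeta).
\end{equation}
Since $\fK$ has colour $i$ with probability $h^{(i)}_2/(t_i\zeta)$, we obtain \eqref{eq:Theta}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:mu}]
The relations between $p_-$ and $p_+$ were proved in Section~\ref{sec:res}. When $\nu=1$, \eqref{eq:ppm} shows that duality exchanges $p_-$ and $p_+$. This gives their position relative to $\psd$.

Let $p$ be separated. If $q>4$ and $p\in[p_-,p_+]$, then $h=\cL h$. So $\fK$ is finite by \eqref{eq:Theta}. By invariance under re-rooting, all clusters are finite.

If $p>p_+$, then $h-\cL h$ is a positive multiple of $h^0$, which is carried by colour $1$. So all dual clusters are finite. If the root cluster is finite, exactly one of its faces contains an infinite part, and we may pass to the next cluster inside that face. Iterating \eqref{eq:finite}, the first $m$ clusters found in this way are all finite with probability
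\[
\sum_i(\cL^mh)^{(i)}_2/(t_i\zeta).
\]
This tends to $0$ because $\Lambda<1$. So an infinite cluster exists almost surely, and it is unique by Proposition~\ref{prop:limit}. The case $p<p_-$ is symmetric.

If $p<p_+$, then $M_1>0$ by Proposition~\ref{prop:phases}, and primal clusters are finite. Weighting each edge of the root cluster by $e^\epsilon$ in \eqref{eq:finite} gives
\[
\mathbb E_\infty\big[e^{\epsilon(|\fK|+1)};\ \fK\text{ is primal}\big]=\big(\partial_f\Phi^{(1)}(e^\epsilon t_c,F_c)\,h\big)_2\big/(t_1\zeta).
\]
This is finite for small $\epsilon>0$ by Lemma~\ref{lem:one}(a). Together with the symmetric argument, this proves (iv).

There remains the point $\nu=1$, $q\le4$, $p=\psd$. Here the local limit is constructed in \cite{She,Che} from a bi-infinite i.i.d.\ word. It is one-ended and its loops are finite, so it has at most one infinite cluster. The existence of an infinite primal cluster is a shift-invariant event, and so has probability $0$ or $1$. By self-duality, an infinite dual cluster has the same probability. Hence both probabilities are $0$.
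\end{proof}

\section{The exponent of the percolation probability}\label{sec:beta}

Let $p>p_+$ and $t=t_c(p)$. We return to the normalisation $h=(1-\cL)^{-1}h^0$. By \eqref{eq:Theta} and \eqref{eq:h0},
\begin{equation}\label{eq:Theta2}
\Theta(p)=\frac{h^0_2}{h^{(1)}_2+h^{(2)}_2/r},\qquad\frac{h^0_2}{h^0_1}=2(S_1+\sqrt{R_1}).
\end{equation}

\begin{Lem}\label{lem:ratio}
As $p\downarrow p_+$, the endpoints $e_1,\dots,e_4$ converge, and $\Theta(p)\sim c\,H_0(\beta)/H(\beta)$. Moreover $T\to0$ if $q\le4$, and $T\to T_*$ if $q>4$.
\end{Lem}

\begin{proof}
For $q>4$, the endpoints converge by Proposition~\ref{prop:local}, and $T\to T_*$ by Proposition~\ref{prop:phases}. For $q\le4$, the four quantities $R_i,S_i$ are lower semicontinuous in $p$, by Fatou's lemma. They satisfy $\sum_i(S_i+2\sqrt{R_i})\le1$, with equality at $p_c$. So they converge to their values at $p_c$, and $T\to0$.

By \eqref{eq:h0}, the transform $U^0$ of $h^0$ is an affine function of $\sqrt{(z-e_1)/(z-e_2)}$. This square root is odd in $w$ and even about $T$. On $0\le\Re w\le T$ its only pole is a simple one at $\ii\pi$. The function
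\[
\sum_{m\ge1}(-1)^{m-1}\frac{\cosh m(T-w)}{\cosh mT}-\frac12=-\frac12\tanh\frac w2+\sum_{m\ge1}(-1)^{m-1}\frac{e^{-mT}\sinh mw}{\cosh mT}
\]
has the same properties, so the two are proportional. Inverting $1-\cL$ by means of \eqref{eq:Lmodes}, we find $\kappa\ne0$ such that the transforms $U_1,U_2$ of $h$ satisfy
\[
\partial_wU^0=\kappa H_0(T-w),\qquad\partial_wU_1=\kappa H(T-w),\qquad\partial_wU_2=-\kappa\,nE(w).
\]
Evaluating at $w=\alpha$ gives $h^0_1/h^{(1)}_1=H_0(\beta)/H(\beta)$.

In view of \eqref{eq:Theta2}, it remains to show that the ratios $h^{(i)}_2/h^{(1)}_1$ converge, with a positive limit for $i=1$. Near $z=\infty$, the function $s=w/T$ is a normalised primitive of $\prod_k(z-e_k)^{-1/2}$, so it converges uniformly. After a common normalisation, $H(sT)$ and $nE(sT)$ also converge locally uniformly. For $q\le4$ this is \eqref{eq:EH}. For $q>4$, both $D_1H(x)$ and $D_1nE(x)$ tend to $n\sinh x$. Hence the Taylor coefficients of $U_i/h^{(1)}_1$ at infinity converge. Positivity follows from $h^{(1)}_2\ge nt_1u_2h^{(1)}_1$, a consequence of \eqref{eq:compare}.
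\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beta}]
\textbf{The case $q\le4$.} As $p\downarrow p_c$, we have $T\to0$. As in Corollary~\ref{cor:touch}, $a=\alpha/T\to a_c$. Since $M_1=0$, Lemma~\ref{lem:smallT} gives
\[
r_0(a)-r\sim c_1\delta,\qquad\nu_0(a)-\nu_0(a_c)\sim c_1c_2\delta .
\]
As $\nu_0'<0$, we get $a_c-a\sim c\delta$. As $r_0'>0$, the two terms in
\[
r_0(a_c)-r=\big(r_0(a_c)-r_0(a)\big)+\big(r_0(a)-r\big)
\]
are both asymptotic to positive multiples of $\delta$. So $p-p_c\sim c\delta$. On the other hand, $\Theta(p)\sim c\sqrt\delta$ by Lemmas~\ref{lem:ratio} and~\ref{lem:smallT}(iii).

\textbf{The case $q>4$.} Here $H(\beta)\sim c/D_1$. The quantity $H_0(\beta)$ has a non-zero limit, because $h_1^0\neq0$. So $\Theta(p)\sim c\,(T-T_*)$.

Use the parametrisation by $(\eta,p)$ from the proof of Proposition~\ref{prop:local}, at $p_0=p_+$. Then $T$ is an analytic function of $(\eta,p)$. To first order in $\eta$, only the endpoint $e_2$ moves, by Lemma~\ref{lem:one}(b). Hence $\partial_\eta T\ne0$ at $(0,p_+)$.

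For $p<p_+$, the critical point $t_c(p)$ lies on the curve $T=T_*$, at some $\eta(p)\asymp M_1$. By \eqref{eq:Nsol}, $M_1\asymp z_0-e_2$. In the proof of Proposition~\ref{prop:N}, the function $\mathsf V$ is smooth in $(\alpha,\xi^2)$ with both partial derivatives non-zero, and $z_0-e_2\asymp\xi^2$. So $z_0-e_2\asymp p_+-p$. Thus the curve $T=T_*$ satisfies $\eta\asymp p_+-p$, which forces $\partial_pT\ne0$ at $(0,p_+)$.

For $p>p_+$, the critical point has $\eta=0$ and $T>T_*$. Therefore $T-T_*\sim c\,(p-p_+)$, which completes the proof.
\end{proof}

\end{document}
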